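# The Peierls stress, and discrete dislocation dynamics as the limit of the atomistic Frenkel–Kontorova model

Claude

*Autonomous unpublished manuscript*

**Abstract.** A dislocation in a crystal lattice moves only if the stress exceeds a threshold, the Peierls stress. The continuum Peierls–Nabarro equation has no such threshold, and its known sharp-interface limits therefore do not tell when discrete dislocation dynamics describes an atomistic crystal. We answer this question for the overdamped Frenkel–Kontorova model of a slip plane with the sinusoidal force law.

First we determine the Peierls stress of the fully relaxed lattice. For a core which is $1/h$ atoms wide, it is asymptotic to $\Theta h^{2\pi\beta}e^{-2\pi/h}$ as $h\to0$. Here $\beta$ is a dispersion coefficient of the lattice, and $\Theta>0$ is given by a Volterra equation. The classical formula misses the power of $h$, which is $h^{\pi}$ for the square lattice.

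Then we pass from the atoms to discrete dislocation dynamics in a single limit, for any number of dislocations of either orientation and through all collisions. If the forces between dislocations dominate the Peierls stress, the limit is the usual dynamics with annihilation. If the two are comparable, the mobility law acquires a threshold and a square-root singularity. If the Peierls stress dominates, the dislocations stay in place for all time.

## 1 Introduction

A crystal deforms plastically when its dislocations glide along slip planes. For straight, parallel dislocations in a common slip plane, glide is described at three levels. The Frenkel–Kontorova model follows the atoms. The Peierls–Nabarro model replaces them by a continuous phase field. Discrete dislocation dynamics retains only the positions of the dislocations.

The first model differs from the other two in a basic respect. In the continuum models an isolated dislocation moves under any nonzero stress. In a lattice it is pinned until the stress reaches the *Peierls stress*. Peierls [Pe] and Nabarro [Na] introduced their model in order to estimate this threshold, and a derivation of dislocation dynamics from atoms has to compare the driving forces with it. In this paper we compute the threshold and then carry out the derivation.

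### 1.1 Position in the literature

Fino, Ibrahim and Monneau [FIM] derived the Peierls–Nabarro equation from the Frenkel–Kontorova model, on the time and length scales of one dislocation core. González and Monneau [GM] derived discrete dislocation dynamics from the Peierls–Nabarro equation for dislocations of one orientation. Patrizi and Valdinoci [PV1, PV2] allowed both orientations and resolved collisions of two or three dislocations. Van Meurs and Patrizi [vMP] treated arbitrary collisions, using the analysis of the particle system in [vMPP]. Their paper is our starting point. Related work treats diverging numbers of dislocations [PS] and curved fronts [PVa, HP], again starting from a continuum equation.

Combining [FIM] with [vMP] gives an iterated limit in which the lattice is removed before the dislocations are separated. On the other hand, lattice models are known to have stable configurations of well separated dislocations [ADGP, HO]. In [ADGP] motion is recovered through a time-discrete scheme which jumps over the energy barriers. These results do not locate the boundary between motion and pinning for the lattice dynamics itself.

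The classical computation of the Peierls stress translates the continuum profile rigidly across the lattice and sums its misfit energy over the atoms. In our units, it gives the order $e^{-4\pi/h}$ in [Pe, Na] and the order $e^{-2\pi/h}$ in [Hu, JD], depending on how the atoms are sampled; see also [LKBK]. It neglects the relaxation of the core and the discreteness of the elastic energy. Each of these changes the energy by far more than the exponentially small oscillation which is being computed.

For a one-dimensional chain with nearest-neighbour springs, the corresponding question is the splitting of separatrices of the standard map, settled by Gelfreich [Ge] following Lazutkin. That reduction is not available for dislocations, because the surrounding crystal produces interactions of infinite range. For solitary waves of nonlocal lattice Schrödinger equations, exponentially small upper bounds on the energy barrier are proved in [JW]. To our knowledge, no asymptotic formula or matching lower bound has been proved for the Peierls stress of a wide dislocation with a smooth force law.

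### 1.2 Main results

Two harmonic half-crystals face each other across the slip plane. Their relative displacement at site $j\in\mathbb Z$ is $u_j$, and a slip by one lattice spacing corresponds to $2\pi$. The atoms away from the slip plane are in equilibrium. Eliminating them gives

$$\dot u_j=-(\Lambda u)_j-h\sin u_j+\Sigma,\qquad (\Lambda u)_j:=\sum_{l\ne0}J_l\,(u_j-u_{j+l}).\tag{FK}$$

Here $\Sigma$ is the applied stress and $h>0$ is the strength of the bonds across the slip plane. We assume that $J_l=J_{-l}\ge0$ is summable, and that the symbol $\lambda(k):=\sum_lJ_l(1-\cos kl)$ satisfies

$$\lambda|_{[0,2\pi]}\in C^3([0,2\pi]),\qquad\lambda>0\ \text{ on }(0,2\pi),\qquad\lambda(k)=k+\beta k^2+O(k^3)\ \text{ as }k\downarrow0,\tag{1.1}$$

for some $\beta\in\mathbb R$.

The main example is the square lattice with nearest-neighbour springs, as in [FIM]. If $\tilde u$ is the bounded discrete harmonic extension of $u$ to $\mathbb Z\times\{0,1,\dots\}$, then $(\Lambda u)_j=3u_j-u_{j-1}-u_{j+1}-\tilde u_{j,1}$. The maximum principle gives $J_l\ge0$, and separation of variables gives

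$$\lambda(k)=2s\sqrt{1+s^2}+2s^2,\qquad s=|\sin(k/2)|,\qquad\beta=\tfrac12 .$$

The constant in the Peierls stress comes from the problem

$$\begin{cases}\displaystyle k\,w(k)=\int_0^{\min\{k,\pi\}}\frac{p}{\lambda(p)}\,w(p)\,w(k-p)\,dp&\text{for }0<k\le2\pi,\\[2mm] w(k)=1-\beta k\log k+\tfrac12\beta k+O(k^{3/2})&\text{as }k\downarrow0.\end{cases}\tag{1.2}$$

It has exactly one continuous solution, which is strictly positive (Lemma 2.1). We set

$$\tau_h:=4\pi\,w(2\pi)\;h^{2\pi\beta}\,e^{-2\pi/h}.\tag{1.3}$$

For $|\Sigma|<h$, a *pinned dislocation* is a stationary solution of (FK) which tends to $\arcsin(\Sigma/h)$ as $j\to-\infty$ and to $2\pi+\arcsin(\Sigma/h)$ as $j\to+\infty$. The *Peierls stress* $\sigma_P(h)$ is the supremum of the stresses $\Sigma$ for which one exists.

**Theorem 1.1 (The Peierls stress).** *For every $\eta\in(0,1)$ there is $h_0>0$ such that the following holds for $h<h_0$.*

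1. *If $|\Sigma|\le(1-\eta)\tau_h$, then there is a nondecreasing pinned dislocation.*
2. *If $(1+\eta)\tau_h\le|\Sigma|<h$, then there is no pinned dislocation.*

*In particular, $\sigma_P(h)/\tau_h\to1$ as $h\to0$.*

We turn to the dynamics. Let $\Omega^N:=\{\mathbf x\in\mathbb R^N:x_1<\dots<x_N\}$, let $\mathbf b\in\{-1,1\}^N$ be the orientations, and let $\sigma\in\mathbb R$. For $\gamma\in[0,\infty)$, the stress on the $i$-th dislocation and the mobility law are

$$s_i(\mathbf x):=\sigma-\sum_{l\ne i}\frac{2b_l}{x_i-x_l},\qquad\mathcal M_\gamma(s):=\operatorname{sgn}(s)\sqrt{(s^2-\gamma^2)_+}\,.$$

Discrete dislocation dynamics with threshold $\gamma$ is the system

$$\dot x_i=-b_i\,\mathcal M_\gamma\big(s_i(\mathbf x)\big),\qquad\mathbf x(0)=\mathbf x^0\in\Omega^N,\tag{P}$$

in which colliding particles of opposite orientation are removed in pairs (Definition 2.2). For $\gamma=\sigma=0$ it is the system of [vMP], up to the unit of time.

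With $H=1_{[0,\infty)}$, we associate to a configuration the step functions

$$V^\theta[\mathbf x](x):=\sum_ib_iH(x-x_i+b_i\theta),\qquad V[\mathbf x]:=V^0[\mathbf x].$$

They are nondecreasing in $\theta\in\mathbb R$. The step function of a solution of (P) is $v(t,x):=V[\mathbf x(t)](x)$, where only the surviving particles are counted.

Let $1/\varepsilon$ be the typical number of atoms between two dislocations. We consider any sequence of parameters with

$$h\to0,\qquad\varepsilon/h\to0,\qquad\tau_h/\varepsilon\to\gamma\in[0,\infty].\tag{1.4}$$

The second condition says that the cores do not overlap initially. The third always holds along a subsequence. For a solution $u$ of (FK) with $\Sigma=\varepsilon\sigma$ we set

$$v_\varepsilon(t,x):=\frac1{2\pi}\,u_{x/\varepsilon}\Big(\frac{ht}{\varepsilon^2}\Big),\qquad t\ge0,\quad x\in\varepsilon\mathbb Z .$$

**Assumption 1.2 (Initial data).** For every $\theta>0$, uniformly on $\varepsilon\mathbb Z$,

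$$V^{-\theta}[\mathbf x^0]-o(1)\le v_\varepsilon(0,\cdot)\le V^{\theta}[\mathbf x^0]+o(1).$$

This allows superpositions of transition layers as in [vMP], and also the step function itself. Below, $v^*$ and $v_*$ are the upper and lower semicontinuous envelopes of $v$. The symbols $\limsup^*$ and $\liminf_*$ denote upper and lower limits as $\varepsilon\to0$ and $(t',x')\to(t,x)$ with $x'\in\varepsilon\mathbb Z$.

**Theorem 1.3 (From atoms to dislocation dynamics).** *Let $N$, $\mathbf b$, $\mathbf x^0$ and $\sigma$ be arbitrary, and let (1.4) and Assumption 1.2 hold.*

1. *If $\gamma<\infty$, then there are solutions of (P), with step functions $\underline v$ and $\overline v$, such that*
$$\underline v_*\le{\liminf}_*\,v_\varepsilon\le{\limsup}^*v_\varepsilon\le\overline v^*\qquad\text{on }[0,\infty)\times\mathbb R.$$
2. *If $\gamma=0$, then (P) has exactly one solution. If $0<\gamma<\infty$, the same is true for all $\sigma$ outside a countable set, which depends on $\gamma,\mathbf b,\mathbf x^0$. In these cases $v_\varepsilon\to v$ locally uniformly away from the trajectories.*
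3. *If $\gamma=\infty$, then $v_\varepsilon(t,x)\to V[\mathbf x^0](x)$, uniformly in $t\in[0,\infty)$ and in $x$ outside any neighbourhood of $\{x_1^0,\dots,x_N^0\}$.*

Both theorems follow from one construction: a dislocation profile whose lattice residual is known up to an error $o(\tau_h)$. We build it in Fourier variables and use it in sub- and supersolutions.

### 1.3 Discussion

We point out three consequences.

First, Theorem 1.1 corrects the classical formula. The rigid profile $\pi+2\arctan h(j-\xi)$ has misfit energy $h\sum_j(1-\cos u_j)=2\pi+4\pi e^{-2\pi/h}\cos2\pi\xi+\dots$, which predicts the Peierls stress $4\pi e^{-2\pi/h}$. Thus, for this model, the exponential rate of [Hu, JD] is the right one. The prediction misses the factor $w(2\pi)h^{2\pi\beta}$. For the square lattice it is too large by a factor of order $h^{-\pi}$.

Second, Theorem 1.3 gives the exact range of validity of the linear law in [GM, vMP] for wide, well separated dislocations. It is the limit of (FK) for all data if and only if $\varepsilon\gg h^{2\pi\beta}e^{-2\pi/h}$. Necessity is already seen for $N=1$ and $\sigma\ne0$.

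Third, a mobility law with a threshold is derived from the atoms, with explicit constants. Square-root depinning in overdamped lattices was found by formal asymptotics and numerics; see [CB]. As an example, the width $d$ of an unloaded dipole obeys $\dot d=-2\mathcal M_\gamma(2/d)$. The dipole annihilates if $d<2/\gamma$ and persists if $d>2/\gamma$. At $d=2/\gamma$ both are possible, so the exceptional set in the uniqueness statement cannot be removed.

Unlike [vMP], we treat only the sinusoidal force law, which is the one used by Peierls and Nabarro. Formula (1.3) depends on the complex singularities of the continuum profile, and we do not expect it to keep its form for general potentials. We also make essential use of $J_l\ge0$, through the comparison principle.

### 1.4 Organization of the paper

Section 2 collects preliminary facts. In Section 3 we construct the profile and the supersolutions, and prove Theorem 1.1. In Section 4 we prove Theorem 1.3.

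## 2 Preliminaries

**Notation.** We write $\tau:=\tau_h$. Constants $C$ do not depend on $h$ or $\varepsilon$. Unless stated otherwise, $o(\cdot)$ refers to $h\to0$ and is uniform in space and time.

We normalize the Fourier transform by $f(x)=\int\hat f(k)e^{ikx}dk$, so that $\widehat{fg}=\hat f*\hat g$. For $f\in W^{1,1}(\mathbb R)$, Poisson's formula

$$\sum_{j\in\mathbb Z}f(x+j)=2\pi\sum_{n\in\mathbb Z}\hat f(2\pi n)e^{2\pi inx}\tag{2.1}$$

holds whenever the right-hand side converges absolutely. On the half-line we write $(f\star g)(k):=\int_0^kf(p)g(k-p)\,dp$.

**Properties of $\Lambda$ and the comparison principle.** We let $\Lambda$ act on bounded functions on $\mathbb R$ by $\Lambda f(x)=\sum_lJ_l(f(x)-f(x+l))$. It commutes with translations and reflections, and its symbol is $\lambda$. Note that $\lambda(2\pi-k)=\lambda(k)$, and that $\lambda(k)/k$ is bounded and Lipschitz on $(0,\infty)$.

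With $A:=h+\sum_lJ_l$, equation (FK) reads $\dot u=A(\mathcal Tu-u)$, where

$$\mathcal Tu:=u+A^{-1}(\Sigma-\Lambda u-h\sin u).\tag{2.2}$$

The map $\mathcal T$ is Lipschitz and order preserving on $\ell^\infty(\mathbb Z)$. Hence (FK) is globally well posed in $\ell^\infty$. Moreover $\mathcal T\underline u-\mathcal T\overline u\le C\|(\underline u-\overline u)_+\|_\infty$. By Gronwall's lemma, a bounded subsolution which starts below a bounded supersolution stays below it.

**The continuum profile.** For $a>0$ let $U_a(x):=\pi+2\arctan(x/a)$. Then

$$1-\cos U_a=aU_a'=\frac{2a^2}{a^2+x^2},\qquad\widehat{U_a'}(k)=e^{-a|k|},\qquad e^{iU_a}=1-2a\int_0^\infty e^{-ak}e^{ikx}dk.\tag{2.3}$$

**The function $w$.**

**Lemma 2.1.** *Problem (1.2) has exactly one solution $w\in C([0,2\pi])$, and $w>0$.*

*Proof.* Existence is shown in the proof of Lemma 3.3. At a first zero of $w$ the integral in (1.2) would be positive, so $w>0$.

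Let $d$ be the difference of two solutions. For $k\le\delta$ with $\delta$ small, we have $k|d(k)|\le\frac94\int_0^k|d|$. The finite number $D:=\sup_{(0,\delta]}k^{-3/2}|d(k)|$ therefore satisfies $D\le\frac9{10}D$, and $d=0$ on $[0,\delta]$. On $[\delta,2\pi]$ we have $|d(k)|\le C\int_0^k|d|$, and Gronwall's lemma applies. ∎

**Solutions of (P).**

**Definition 2.2.** A solution of (P) consists of times $0=T_0<\dots<T_K<T_{K+1}=\infty$ and, on each $[T_k,T_{k+1})$, a strictly ordered $C^1$ solution of the differential equation for the surviving particles. As $t\uparrow T_k$, $1\le k\le K$, the positions have limits, not all distinct. A maximal group of particles with a common limit is a *cluster*; it may be a single particle. At time $T_k$ a cluster of total orientation $0$ is removed, and a cluster of total orientation $\pm1$ is replaced by one particle of that orientation at the limit point.

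The next lemma shows that no other clusters occur. Together with Peano's theorem it gives the existence of solutions. The proof adapts two arguments from [vMPP].

**Lemma 2.3.** *Let $\mathbf x:[t_0,T)\to\Omega^n$ be a non-extendable solution of the differential equation in (P), with $T<\infty$. Then $\mathbf x(T-)$ exists, it does not belong to $\Omega^n$, and the orientations in each cluster alternate.*

*Proof.* Since $|\mathcal M_\gamma(s)-s|\le\gamma$, we have $\dot x_i=\sum_{l\ne i}2b_ib_l/(x_i-x_l)+O(1)$. For integers $p\ge1$ this gives

$$\frac d{dt}\sum_ix_i^p=p\sum_{i\ne l}b_ib_l\frac{x_i^{p-1}-x_l^{p-1}}{x_i-x_l}+O\Big(\sum_i|x_i|^{p-1}\Big).$$

The case $p=2$ shows that $\mathbf x$ is bounded. Hence all power sums are Lipschitz. The polynomial $\prod_i(z-x_i(t))$ therefore converges as $t\uparrow T$, and so do its ordered roots. The limit is not in $\Omega^n$, since $\mathbf x$ cannot be extended.

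Let $d(t)$ be the smallest gap between neighbours of equal orientation, if there are any, and let it be attained by $x_i,x_{i+1}$. If $d_l$ is the distance from $x_l$ to this pair, then

$$\dot x_{i+1}-\dot x_i=\frac4d-2d\sum_{l\ne i,i+1}\frac{b_ib_l}{d_l(d_l+d)}+O(1).$$

Consider one side of the pair. If a particle has orientation $b_i$ and its inner neighbour has orientation $-b_i$, the two together contribute negatively to the sum. The $p$-th of the remaining particles of orientation $b_i$ has $d_l\ge pd$. Each side thus contributes at most $d^{-2}\sum_{p<n}\frac1{p(p+1)}=d^{-2}(1-\frac1n)$. It follows that $\dot d\ge\frac4{nd}-C$ almost everywhere, so $d$ stays away from zero. ∎

## 3 Proof of Theorem 1.1

### 3.1 Outline of the proof

For small $h$, let $a$ be the large solution of

$$\frac1h=a-\beta\Big(\log a+\frac12\Big),\qquad\text{and set}\quad\mu:=\frac1{ha}=1+O\Big(\frac{\log a}a\Big).\tag{3.1}$$

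The number $a$ is the effective core width. Its logarithmic correction produces the power of $h$ in (1.3). The central statement is the following.

**Proposition 3.1 (The lattice profile).** *For small $h$ there is $\Phi\in C^1(\mathbb R)$, with $\Phi(-\infty)=0$ and $\Phi(+\infty)=2\pi$, such that uniformly on $\mathbb R$*

$$\Lambda\Phi+h\sin\Phi=-\tau\sin(2\pi x)\,(1-\cos U_a)+o(\tau),\tag{3.2}$$

$$\Phi'=h(1-\cos U_a)+o(h),\tag{3.3}$$

$$|\Phi-U_a|\le o(1)\Big(\frac a{a+|x|}+\frac\tau h\Big).\tag{3.4}$$

The obstruction to solving $\Lambda U+h\sin U=0$ on the real line is the zero of $\lambda$ at $2\pi$. We therefore solve this equation only for frequencies $|k|\le4$ (Section 3.3). Any cutoff in $(\pi,2\pi)$ would do. A cutoff below $2\pi$ avoids the zero, and a cutoff above $\pi$ makes the square of the residual $o(\tau)$.

The force on the dislocation is then the projection of the residual on the translation mode. We compute it in Section 3.4, where the cutoff cancels and (1.2) appears. One linear correction removes the rest of the residual (Section 3.5). Sections 3.6 and 3.7 turn $\Phi$ into barriers.

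Reading off exponentially small terms from a Volterra equation in frequency is a formal method of Akylas and Yang [AY]. Positivity was used by Suris [Su] to show that splitting constants of standard-like maps do not vanish.

### 3.2 Preparation

**A weighted sine transform.** For a function $y$ on $(0,\infty)$ let

$$\mathcal F[y](x):=2\int_0^\infty y(k)e^{-ak}\sin(kx)\,dk,\qquad\text{so that}\quad\widehat{\mathcal F[y]}(k)=-i\operatorname{sgn}(k)\,y(|k|)e^{-a|k|}.$$

By (2.3),

$$U_a=\pi+\mathcal F[1/k],\qquad\sin U_a=-a\mathcal F[1],\qquad\Lambda\mathcal F[y]=\mathcal F[\lambda y],\qquad U_a'\,\mathcal F[y]=\mathcal F[Gy],\tag{3.5}$$

where

$$Gy(k):=\int_0^\infty e^{a(k-p)}\big(e^{-a|k-p|}-e^{-a(k+p)}\big)y(p)\,dp=\int_0^k\!\!\int_0^\infty2ae^{-2aq}\,y(p+q)\,dq\,dp.\tag{3.6}$$

The two expressions agree because they vanish at $k=0$ and have the same derivative.

Set $\omega(k):=|k|+1/a$ and

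$$y_0:=-\beta\Big(\log\omega-\frac1{2a\omega}\Big).$$

For $y=y_0$, an integration by parts shows that the inner integral on the right of (3.6) equals $-\beta\log\omega(p)$. Hence, by (3.1),

$$\omega y_0-Gy_0=-\beta k+\frac\beta a\Big(\log a+\frac12\Big)=1-\mu-\beta k.\tag{3.7}$$

This identity is the reason for the choice of $a$.

**Norms.** Let $1\le M\le a/4$. For $f$ on $\mathbb R$ and $z$ on $(0,\infty)$, define

$$\|f\|_*:=\int|\hat f|e^{(a-M)|k|}dk,\qquad\|f\|_s:=\sup_k\frac{|\hat f(k)|e^{(a-M)|k|}}{\omega(k)^s},\qquad|z|_s:=\sup_{k>0}\frac{|z(k)|e^{-Mk}}{\omega(k)^s}.$$

Thus $|z|_s=\|\mathcal F[z]\|_s$. We claim that

$$\begin{gathered}\|fg\|_*\le\|f\|_*\|g\|_*,\qquad\|fg\|_{1/2}\le\|f\|_*\|g\|_{1/2},\\ \|f\sin U_a\|_{3/2}+\|f\cos U_a\|_{3/2}\le5a\|f\|_{1/2}.\end{gathered}\tag{3.8}$$

The first inequality is clear. The weight $\varpi:=\omega^{1/2}e^{-(a-M)|k|}$ decreases in $|k|$, and $\log\varpi$ is $(a-M)$-Lipschitz. This gives the second. For $k\ge0$, splitting the convolution at $0$ and at $k$ gives $e^{-a|\cdot|}*\varpi\le(k+2/a)\varpi\le2\omega\varpi$. The third inequality follows, since the transforms of $\sin U_a$ and $1-\cos U_a$ have modulus $ae^{-a|k|}$, and $1\le a\omega$.

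Next we claim that

$$|Gz|_{3/2}\le\sqrt{2/3}\;|z|_{1/2},\qquad|Gz|_{1/2}\le\frac2M\,|z|_{1/2}.\tag{3.9}$$

The kernel of $G$ is nonnegative. By (3.6), $G\omega=\frac12k(k+3/a)$ and $G(e^{2M\cdot})\le\frac43ke^{2Mk}$. The Cauchy–Schwarz inequality then gives

$$\big(G(\omega^{1/2}e^{M\cdot})\big)^2\le\tfrac23k^2(k+3/a)e^{2Mk}\le\tfrac23\omega^3e^{2Mk},$$

which is the first bound. The second follows from (3.6) and $\omega(p+q)\le\omega(p)e^{aq}$.

### 3.3 The truncated problem

We look for $U=U_a+\psi$ with $\psi=\mathcal F[y]$ and $y$ real. By (2.3) and (3.5),

$$U=\pi+\mathcal F[r/k],\quad r:=1+ky,\qquad\sin U=-a\mathcal F[S],\quad S:=1+\tilde Gy+\mathcal N(y).\tag{3.10}$$

Here $\tilde G:=G-a^{-1}$, and $\mathcal N$ is defined by

$$a\,\mathcal F[\mathcal N(y)]=(1-\cos\psi)\sin U_a+(\psi-\sin\psi)\cos U_a .$$

Let $m(k):=k/\lambda(k)$ for $0<k\le4$, and $m(k):=0$ for $k>4$. The truncated problem is

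$$\mu\,r=mS\qquad\text{on }(0,\infty).\tag{3.11}$$

**Lemma 3.2.** *There is $M\ge1$ such that, for all small $h$, (3.11) has a solution with*

$$|y-y_0|\le C\omega^{1/2}\ \text{ on }(0,4],\qquad|y|\le C\omega^{-1/8},\qquad|S|\le Ce^{2Mk},\qquad\|\psi\|_*\le1.\tag{3.12}$$

*Proof.* Write $y=y_0+z$. For $k>4$, (3.11) says that $y=-1/k$. For $k\le4$, by (3.7), it is equivalent to $\omega z=Gz+B(y)$, where

$$B(y):=(m-1+\beta k)+(1-\mu)ky+(m-1)\tilde Gy+m\mathcal N(y).$$

For $\delta\in(0,1)$, let $\mathcal Z$ be the set of Borel functions $z$ with $|z|_{1/2}\le\delta$ and $y_0+z=-1/k$ on $(4,\infty)$. It is complete, and it is nonempty if $M$ is large. Define $\Gamma z:=\omega^{-1}(Gz+B(y))$ on $(0,4]$ and $\Gamma z:=z$ on $(4,\infty)$. We show that $\Gamma$ is a contraction of $\mathcal Z$. Until $M$ and $\delta$ are fixed, the constants $C$ do not depend on them.

Split $y=y_1+z_1$ with $z_1:=z1_{(0,4]}$. Then $y_1$ does not depend on $z$, and $|y_1|\le C\omega^{-1/8}$. By (3.6), $|\tilde Gy_1|\le C\omega^{7/8}$. By (1.1), $|m-1|\le Ck$ and $|m-1+\beta k|\le Ck^2$. Therefore

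$$|m-1+\beta k|_{3/2}+|(m-1)\tilde Gy_1|_{3/2}\le CM^{-3/8},\qquad|(1-\mu)ky_1|_{3/2}\le C|1-\mu|a^{5/8}=o(1).$$

By (3.9), the terms which are linear in $z_1$ satisfy

$$|(1-\mu)kz_1+(m-1)\tilde Gz_1|_{3/2}\le\big(C/M+o(1)\big)|z_1|_{1/2}.$$

It remains to estimate $\mathcal N$. Let $\psi_1:=\mathcal F[y_1]$. We have $\|\psi_1\|_*\le CM^{-7/8}$ and $\|\mathcal F[z_1]\|_*\le C\delta$, so we may assume that $\|\psi\|_*\le1$. For $k>0$,

$$e^{ak}|\widehat{\psi_1^2}(k)|\le C\int_0^kp^{-1/8}(k-p)^{-1/8}dp+C\int_0^\infty q^{-1/4}e^{-2aq}dq\le C\omega^{3/4}.$$

Hence $\|\psi_1^2\|_{1/2}\le CM^{-1/4}$, and (3.8) gives $\|\psi^2\|_{1/2}\le C(M^{-1/4}+\delta^2)$. We expand $1-\cos\psi$ and $\psi-\sin\psi$ in power series and use (3.8) again. For $z,z'\in\mathcal Z$ and the corresponding $y,y'$, this yields

$$|\mathcal N(y)|_{3/2}\le C(M^{-1/4}+\delta^2),\qquad|\mathcal N(y)-\mathcal N(y')|_{3/2}\le C(M^{-7/8}+\delta)\,|z-z'|_{1/2}.$$

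Together with (3.9), these estimates give

$$|1_{(0,4]}\Gamma z|_{1/2}\le\sqrt{2/3}\,\delta+C(M^{-1/4}+\delta^2)+o(1),\qquad\operatorname{Lip}\Gamma\le\sqrt{2/3}+C(M^{-1/4}+\delta)+o(1).$$

We choose $\delta$ small, then $M$ large, and then $h$ small. Now $\Gamma$ is a contraction of $\mathcal Z$, and its fixed point satisfies (3.12) by the estimates above. ∎

From now on $M$ is fixed and $U$ is given by Lemma 3.2. The function $r$ is bounded, vanishes for $k>4$, and equals $1+O(k^{7/8})$. By (3.10) and (3.11),

$$\widehat{U'}(k)=r(|k|)e^{-a|k|},\qquad R:=\Lambda U+h\sin U=-ha\,\mathcal F[S1_{(4,\infty)}].\tag{3.13}$$

It follows from (3.12) that $U-U_a$ vanishes at infinity, and that

$$\|U-U_a\|_\infty\le Ca^{-7/8},\quad\|U'-U_a'\|_\infty\le Ca^{-15/8},\quad\|U'\|_{H^2}\le C,\quad\|R\|_{H^2}\le Ce^{-4a}.\tag{3.14}$$

### 3.4 The force exerted by the lattice

**Lemma 3.3.** *Problem (1.2) has a continuous solution $w$, and*

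$$\lim_{h\to0}\int_4^{2\pi}S(k)\,r(2\pi-k)\,dk=2\pi e^{\pi\beta}w(2\pi).\tag{3.15}$$

*Proof.* Since (1.2) has at most one solution, it is enough to argue along subsequences. By (3.12) we may assume that $y\rightharpoonup y_\infty$ weakly in $L^2_{\rm loc}([0,\infty))$, where $y_\infty=-\beta\log k+O(k^{1/2})$ on $(0,4)$.

For $f\in L^1_{\rm loc}([0,\infty))$ define the continuous function

$$E(f):=1+\sum_{n\ge1}\frac1{n!}\,1\star f^{\star n}.$$

Multiplication by $k$ is a derivation for $\star$, and $1\star1=k$. Therefore

$$kE(f)=(1+kf)\star E(f).\tag{3.16}$$

*Step 1: $S\to S_\infty:=E(y_\infty)$ almost everywhere.* Let $Y(k):=\operatorname{sgn}(k)y(|k|)e^{-a|k|}$, which is the transform of $i\psi$. Set $e_+(k):=e^{-ak}1_{k>0}$ and $I_n(k):=e^{a|k|}(e_+*Y^{*n})(k)$, so that $I_0=1_{k>0}$. We expand $e^{iU}=e^{iU_a}\sum_n(i\psi)^n/n!$ by (2.3) and take the imaginary part. For $k>0$ this gives

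$$S(k)=\sum_{n\ge0}\frac{I_n(k)-I_n(-k)}{n!}-\frac{e^{ak}}{2a}\sum_{n\ge1}\frac{Y^{*n}(k)-Y^{*n}(-k)}{n!}.$$

Since $\|\psi\|_*\le1$ and $|y|\le Ca^{1/8}$, we have $|I_n(k)|\le e^{M|k|}$ and $e^{a|k|}|Y^{*n}(k)|\le Ca^{1/8}e^{M|k|}$. So the second term tends to zero, and in the first we may pass to the limit termwise.

For $n\ge1$, with $p_0:=k-p_1-\dots-p_n$,

$$I_n(k)=\int_{\{p_0>0\}}e^{-a(|p_0|+\dots+|p_n|-|k|)}\prod_{i=1}^n\operatorname{sgn}(p_i)\,y(|p_i|)\,dp_1\cdots dp_n .$$

The region in which the exponent is nonzero contributes $o(1)$, by $|y(p)|\le Cp^{-1/8}$ and dominated convergence. For $k<0$ this region is everything. For $k>0$ the rest is the simplex where all $p_i\ge0$, which contributes $(1\star y^{\star n})(k)$. This tends to $(1\star y_\infty^{\star n})(k)$, because the tensor powers of $y$ converge weakly in $L^2((0,k)^n)$. Step 1 is proved.

By (3.11), it follows that $r\to r_\infty:=1+ky_\infty=mS_\infty$, boundedly and almost everywhere.

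*Step 2: existence of $w$.* Let $f_1:=k^{-1}r_\infty1_{(\pi,\infty)}$ and $S_0:=E(y_\infty-f_1)$. Since $f_1\star f_1$ vanishes on $[0,2\pi]$,

$$S_\infty=S_0\ \text{ on }[0,\pi],\qquad S_\infty(2\pi)=S_0(2\pi)+\int_\pi^{2\pi}\frac{r_\infty(k)}kS_\infty(2\pi-k)\,dk.\tag{3.17}$$

By (3.16), $kS_0=(1_{(0,\pi]}mS_0)\star S_0$. The expansion of $y_\infty$ gives $S_0=1-\beta k\log k+\beta k+O(k^{3/2})$. Hence $w:=e^{-\beta k/2}S_0$ solves (1.2).

*Step 3: the cutoff cancels.* The limit in (3.15) is $I:=\int_4^{2\pi}S_\infty(k)r_\infty(2\pi-k)\,dk$. We have $S_\infty1_{(0,4]}=\lambda r_\infty/k$. So (3.16) at $k=2\pi$ gives

$$2\pi S_\infty(2\pi)-I=\int_0^{2\pi}\frac{\lambda(k)}k\,r_\infty(k)\,r_\infty(2\pi-k)\,dk.$$

We fold this integral about $\pi$ and use $\lambda(k)=\lambda(2\pi-k)$. It becomes

$$\int_\pi^{2\pi}\frac{2\pi\,\lambda(2\pi-k)}{k(2\pi-k)}\,r_\infty(k)\,r_\infty(2\pi-k)\,dk=2\pi\int_\pi^{2\pi}\frac{r_\infty(k)}kS_\infty(2\pi-k)\,dk.$$

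By (3.17), $I=2\pi S_0(2\pi)=2\pi e^{\pi\beta}w(2\pi)$. ∎

**Lemma 3.4.** *Uniformly in $x\in\mathbb R$,*

$$\sum_j(RU')(x+j)=-2\pi\tau\big(\sin2\pi x+o(1)\big),\qquad\sum_jU'(x+j)^2=2\pi h\,(1+o(1)).$$

*Proof.* The function $RU'$ is odd and belongs to $W^{1,1}$. By (3.13), for $n\ge1$,

$$\widehat{RU'}(2\pi n)=iha\int_4^\infty S(k)\,r(|2\pi n-k|)\,e^{-a(k+|2\pi n-k|)}dk .$$

For $n\ge2$ this is $O(e^{-2\pi n(a-2M)})$. For $n=1$ the range $k>2\pi$ contributes $O(e^{-2\pi a}/a)$, and the remaining range is given by Lemma 3.3. By (3.1), $e^{-2\pi a}=e^{-\pi\beta}a^{-2\pi\beta}e^{-2\pi/h}$. Hence $\widehat{RU'}(2\pi)=\frac i2\tau(1+o(1))$, and (2.1) gives the first formula.

The transform of $(U')^2$ equals $2\int_0^4r^2e^{-2ak}dk=(1+o(1))/a$ at $0$. It is $O(e^{-2\pi a})$ at $\pm2\pi$ and vanishes outside $[-8,8]$. So (2.1) gives the second formula. ∎

### 3.5 Relaxation of the core

For $x\in\mathbb R$ we write $f_x:=(f(x+j))_{j\in\mathbb Z}$. In this subsection $\|\cdot\|$ is the norm of $\ell^2(\mathbb Z)$ or its operator norm. Recall that $\|f_x\|\le C\|f\|_{H^1}$.

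Let $L_x:=\Lambda+h\cos U_x$, and let $\Pi_x$ be the orthogonal projection on $U'_x$. Differentiating the definition of $R$ gives $L_xU_x'=R'_x$. By (3.14) and Lemma 3.4,

$$\nu:=\sup_x\|L_x\Pi_x\|\le Ca^{1/2}e^{-4a}.\tag{3.18}$$

**Lemma 3.5.** *For small $h$ and all $x$, we have $L_x+h\Pi_x\ge h/4$.*

*Proof.* Write $f\in\ell^2$ as $f_j=\int_{-\pi}^\pi g(k)e^{ik(x+j)}dk$. Then $\|f\|^2=2\pi\int|g|^2$ and $\langle f,\Lambda f\rangle=2\pi\int\lambda|g|^2$. Let $\mathcal H$ be the hyperplane $\int_{-\pi}^\pi g(k)e^{-a|k|}dk=0$. For $f\in\mathcal H$, (2.1) gives

$$\sum_jU_a'(x+j)|f_j|^2=2\pi\iint g(k)\overline{g(p)}\Big(\sum_ne^{-a|2\pi n-k+p|}e^{2\pi inx}-e^{-a|k|-a|p|}\Big)dk\,dp .$$

The subtracted term is at most the term with $n=0$. So the modulus of the kernel is symmetric in $(k,p)$, and its integral over $p\in[-\pi,\pi]$ is at most $\frac2a(1-e^{-a|k|}+e^{-a\pi})$. Since $h\cos U=h-haU_a'+o(h)$, the inequality $2|g(k)g(p)|\le|g(k)|^2+|g(p)|^2$ yields

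$$\langle f,L_xf\rangle\ge2\pi h\int_{-\pi}^\pi\Big(\frac{\lambda(k)}h-1+2e^{-a|k|}-o(1)\Big)|g|^2dk .$$

By (1.1), $\lambda(k)/h\ge\min\{a|k|,2\}-o(1)$ on $[-\pi,\pi]$. Also $\min\{t,2\}-1+2e^{-t}\ge\log2>\frac12$ for $t\ge0$. Hence $\langle f,L_xf\rangle\ge\frac h2\|f\|^2$ on $\mathcal H$. By (3.18), $U_x'\notin\mathcal H$.

For every $f$, the quadratic forms of $L_x$ at $f$ and at $(1-\Pi_x)f$ differ by at most $3\nu\|f\|^2$. Every $f^\perp$ orthogonal to $U'_x$ equals $(1-\Pi_x)f$ for some $f\in\mathcal H$, and $\|f\|\ge\|f^\perp\|$. Thus $\langle f^\perp,L_xf^\perp\rangle\ge(\frac h2-3\nu)\|f^\perp\|^2$. It follows that $L_x+h\Pi_x\ge\frac h2-6\nu$. ∎

*Proof of Proposition 3.1.* Define

$$\phi_x:=-(L_x+h\Pi_x)^{-1}(1-\Pi_x)R_x .$$

Replacing $x$ by $x+1$ shifts this sequence by one site, so it comes from a single real function $\phi$ on $\mathbb R$. By (3.14), the maps $x\mapsto R_x,U_x',L_x$ are $C^1$. Lemmas 3.4 and 3.5 then show that $x\mapsto\phi_x$ is $C^1$, with

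$$\|\phi_x\|+\|\partial_x\phi_x\|\le a^Ce^{-4a}.$$

Moreover $\phi$ vanishes at infinity, because $\{\phi_x:0\le x\le1\}$ is compact in $\ell^2$. We set $\Phi:=U+\phi$. Its limits at infinity and (3.3) follow from Section 3.3 and (2.3).

Applying $\Pi_x$ to the equation for $\phi_x$ gives $h\Pi_x\phi_x=-\Pi_xL_x\phi_x$, which has norm at most $\nu\|\phi_x\|$. Therefore, in $\ell^\infty$,

$$(\Lambda\Phi+h\sin\Phi)_x=R_x+L_x\phi_x+O(\|\phi_x\|^2)=\Pi_xR_x+O(a^Ce^{-8a}).$$

The error is $o(\tau)$, because $8>2\pi$. By Lemma 3.4, $\Pi_xR_x=-\frac\tau h(\sin2\pi x+o(1))U_x'$. Since $U'=h(1-\cos U_a)+o(h)$, this proves (3.2).

It remains to prove (3.4). Let $D:=\Phi-U_a$ and $d:=\|D\|_\infty\le Ca^{-7/8}$. The bound on $d$ gives (3.4) for $|x|\le2a^{3/2}$.

Let $\ell\ge a^{3/2}$. By (3.5), $\Lambda U_a+h\sin U_a=\mathcal F[\lambda/k-ha]$. The function $(\lambda/k-ha)e^{-ak}$ has total variation $o(1)$ on $(0,\infty)$. An integration by parts therefore gives $|\Lambda U_a+h\sin U_a|\le o(1)/|x|$. Together with (3.2), we obtain on $\{|x|\ge\ell\}$ that

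$$|\Lambda D+c(x)D|\le\varrho,\qquad\text{with}\quad c\ge h/2,\quad0<\varrho\le o(1)(\tau+1/\ell).$$

Fix $\vartheta\in C_c^\infty((-2,2))$ with $\vartheta\ge0$ and $\vartheta=1$ on $[-1,1]$. Since $\lambda(k)\le C|k|$, we have $|\Lambda(\vartheta(\cdot/\ell))|\le C_1/\ell$. The function

$$P:=d\,\vartheta(\cdot/\ell)+\frac2h\Big(\varrho+\frac{C_1d}\ell\Big)$$

satisfies $P\ge|D|$ on $[-\ell,\ell]$ and near infinity, and $(\Lambda+c)P\ge\varrho$ on $\{|x|\ge\ell\}$. At a positive maximum of $\pm D-P$ we would have $(\Lambda+c)(\pm D-P)>0$, which is impossible. Hence $|D|\le P$. Evaluating at $x=\pm2\ell$ proves (3.4). ∎

### 3.6 Construction of supersolutions

We superpose copies of $\Phi$, as in [GM, PV1], and add a decaying term of Fife–McLeod type [FM]. Because of (3.3), no corrector for the stress is needed.

**Lemma 3.6.** *Fix $n\ge0$, $\mathbf b\in\{-1,1\}^n$ and $C_0>0$. Along a sequence $h\to0$, let $\kappa>0$, $q_0\ge0$ and $\Sigma$ satisfy*

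$$\kappa/h\to0,\qquad q_0\to0,\qquad\tau+|\Sigma|\le C_0\kappa .$$

*Set $q(t):=\kappa/h+q_0e^{-ht/2}$. Suppose that on a time interval starting at $0$,*

$$h\dot X_i=\tau\sin2\pi X_i+F_i(t)+hq(t),\qquad i=1,\dots,n,\tag{3.19}$$

*where the $F_i$ are continuous, and that the positions $\xi_i:=-b_iX_i$ satisfy*

$$\xi_{i+1}-\xi_i\ge\frac1{C_0\kappa},\qquad\Sigma-\sum_{l\ne i}\frac{2b_l}{\xi_i-\xi_l}\le F_i\le C_0\kappa.\tag{3.20}$$

*Then, for $h$ below a threshold which does not depend on the interval or on the $X_i$,*

$$\overline u_j(t):=\sum_{i=1}^n\Big(\Phi\big(b_ij+X_i(t)\big)+\pi(b_i-1)\Big)+\frac\Sigma h+q(t)\tag{3.21}$$

*is a supersolution of (FK) on that interval.*

*Proof.* Fix $(t,j)$. Write $\Phi_l:=\Phi(b_lj+X_l)$, $\chi_l:=1-\cos U_a(j-\xi_l)$ and $Q:=\Sigma/h+q$. Let $\xi_i$ be a position nearest to $j$. If $n=0$, all terms with indices $i,l$ are absent.

For $l\ne i$ we have $|j-\xi_l|\ge1/(2C_0\kappa)\gg a$. So $\chi_l=o(1)$, and (3.4) gives

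$$\Phi_l\in\delta_l+2\pi\mathbb Z,\qquad h\delta_l=-\frac{2b_l}{j-\xi_l}+o(\kappa).$$

Put $\delta:=\sum_{l\ne i}\delta_l$. Since $|\delta_l|+|Q|\le Cq=o(1)$ and $\cos\Phi_i=1-\chi_i+o(1)$,

$$\sin\overline u_j-\sum_l\sin\Phi_l=Q-\chi_i(\delta+Q)+o(q).$$

We also have $|\dot X_l|\le Cq$ and $\sin2\pi(b_lj+X_l)=\sin2\pi X_l$. Hence (3.2), (3.3) and (3.19) give

$$\begin{aligned}\dot{\overline u}_j+(\Lambda\overline u)_j+h\sin\overline u_j-\Sigma&=\dot q+hq+\chi_i\big(h\dot X_i-\tau\sin2\pi X_i-h\delta-hQ\big)+o(hq)\\&=\dot q+hq+\chi_i\Big(F_i-\Sigma+\sum_{l\ne i}\frac{2b_l}{j-\xi_l}\Big)+o(hq).\end{aligned}$$

Since $\chi_i|j-\xi_i|\le a$, replacing $j$ by $\xi_i$ in the last sum costs $O(a\kappa^2)=o(hq)$. After this replacement the bracket is nonnegative by (3.20). As $\dot q+hq\ge hq/2$, the lemma follows. ∎

### 3.7 Pinning and depinning

Fix $\eta\in(0,1)$, and let $\kappa:=\eta\tau/2$ and $|\Sigma|\le2\tau$. We apply Lemma 3.6 with $n=1$, once with $b_1=1$ and once with $b_1=-1$ after the symmetry $(u,\Sigma)\mapsto(-u,-\Sigma)$. If

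$$h\dot X^\pm=\tau\sin2\pi X^\pm\pm\Sigma+hq,\tag{3.22}$$

then

$$\overline u_j:=\Phi(X^++j)+\frac\Sigma h+q,\qquad\underline u_j:=2\pi-\Phi(X^--j)+\frac\Sigma h-q$$

are a supersolution and a subsolution. The lemma applies along arbitrary sequences, so the required smallness of $h$ is uniform in $\Sigma$.

*Proof of Theorem 1.1(1).* Let $|\Sigma|\le(1-\eta)\tau$ and $q_0=0$. Then (3.22) has arbitrarily large constant solutions $X^\pm$. Since $U_a\ge C^{-1}a/(a+|x|)$, estimate (3.4) gives $\Phi\ge-\kappa/h$ on $\mathbb R$. Also $\Phi\ge2\pi-\kappa/h$ near $+\infty$. For large $X^\pm$, therefore,

$$\underline u_j\le\frac\Sigma h+2\pi H(j)\le\overline u_j\qquad\text{for all }j.$$

The sequence $u^0_j:=\sup_{l\le j}\underline u_l$ is nondecreasing and lies between $\underline u$ and $\overline u$. The map $\mathcal T$ of (2.2) preserves order and commutes with shifts. Hence $u^0\le\mathcal Tu^0$, while $\mathcal T\overline u\le\overline u$. So the iterates $\mathcal T^nu^0$ increase to a nondecreasing stationary solution $u$, with $\underline u\le u\le\overline u$.

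By dominated convergence, the limits of $u$ at $\mp\infty$ solve $h\sin u=\Sigma$. They lie within $C\tau/h$ of $0$ and $2\pi$. Thus $u$ is a pinned dislocation. ∎

*Proof of Theorem 1.1(2).* By the symmetry $u_j\mapsto2\pi-u_{-j}$, we may assume that $u$ is a pinned dislocation for a stress $\Sigma\ge\Sigma_1:=(1+\eta)\tau$. Then $u$ is a supersolution for the stress $\Sigma_1$. We claim that for integers $n\le0$,

$$u\ge2\pi n\quad\Longrightarrow\quad u\ge2\pi(n+1).$$

Take $\underline u$ with stress $\Sigma_1$ and $q_0:=\|\Phi-U_a\|_\infty+\Sigma_1/h+h$. Then $\underline u_j(0)\le U_a(j-X^-(0))-h$. We have $u_j\ge2\pi$ for all $j$ larger than some $j_0$. If $X^-(0)$ is large, then $\underline u_j(0)\le0$ for $j\le j_0$. Hence $2\pi n+\underline u\le u$ initially, and so for all times.

By (3.22), $h\dot X^-\le-\eta\tau/2+hq_0e^{-ht/2}$, so $X^-\to-\infty$. Thus $\underline u_j(t)\to2\pi+(\Sigma_1-\kappa)/h>2\pi$ for each $j$, which proves the claim.

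Since $u$ is bounded, finitely many applications of the claim give $u\ge2\pi$. This contradicts the limit of $u$ at $-\infty$. ∎

## 4 Proof of Theorem 1.3

### 4.1 Outline of the proof

By the symmetry $(u,\mathbf b,\sigma)\mapsto(-u,-\mathbf b,-\sigma)$, it is enough to prove upper bounds. We write $v_\varepsilon\preceq f$ on a set if $v_\varepsilon\le f+o(1)$ uniformly on its lattice points. Until Section 4.5 we assume that $\gamma<\infty$.

Between collisions we use Lemma 3.6 and average the oscillating term in (3.19), which produces $\mathcal M_\gamma$. At a collision we take the minimum of two shifted upper bounds. This device comes from [PV2] and was extended to general collisions in [vMP]. An induction over the collision times completes the proof.

### 4.2 Upper bounds before collision

A *barrier path* is a $C^1$ map $\overline{\mathbf x}:[t_0,t_1]\to\Omega^n$, with $n\ge0$ and orientations $\mathbf b$, such that

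$$\dot{\overline x}_i=-b_i\mathcal M_\gamma(g_i(t))\qquad\text{for some continuous functions }g_i>s_i(\overline{\mathbf x}).$$

A collision-free solution of the differential equation in (P) with a stress $\sigma'>\sigma$ is a barrier path. A barrier path remains one after a sufficiently small constant shift.

**Lemma 4.1.** *Let $\overline{\mathbf x}$ be a barrier path with $v_\varepsilon(t_0,\cdot)\preceq V[\overline{\mathbf x}(t_0)]$. Then $v_\varepsilon\preceq V^\theta[\overline{\mathbf x}(t)]$ on $[t_0,t_1]\times\mathbb R$ for every $\theta>0$.*

*Proof.* We choose $\eta>0$, and decrease $\theta$, so that every $\mathbf x$ with $\max_i|x_i-\overline x_i(t)|\le\theta$ has gaps at least $\theta$ and satisfies $s_i(\mathbf x)\le g_i(t)-\eta$.

In Lemma 3.6, with time counted from $ht_0/\varepsilon^2$, we take

$$\kappa=\eta\varepsilon,\qquad F_i=\varepsilon(g_i-\eta),\qquad\varepsilon\xi_i(0)=\overline x_i(t_0)-b_i\theta/2.$$

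Since $\varepsilon a\to0$, (3.4) and the hypothesis allow us to choose $q_0\to0$ such that $u\le\overline u$ initially. The functions $Z_i(t):=\varepsilon X_i(h(t-t_0)/\varepsilon^2)$ solve

$$\dot Z_i=g_i(t)+\frac\tau\varepsilon\sin\frac{2\pi Z_i}\varepsilon+e_\varepsilon(t),\qquad e_\varepsilon(t):=\frac{hq_0}\varepsilon\,e^{-h^2(t-t_0)/(2\varepsilon^2)}.$$

Consider first the autonomous equation $\dot Z=g+\frac\tau\varepsilon\sin(2\pi Z/\varepsilon)$. If $|g|\le\tau/\varepsilon$, its solutions stay between consecutive equilibria. Otherwise they move by $\varepsilon\operatorname{sgn}g$ in each time interval of length $\varepsilon/\sqrt{g^2-(\tau/\varepsilon)^2}$. In both cases

$$|Z(t)-Z(t')-\mathcal M_{\tau/\varepsilon}(g)(t-t')|\le\varepsilon .$$

Now fix a small $\delta>0$. On $[t_0,t_0+\delta]$, $Z_i$ moves by at most $C\delta+o(1)$, because $\int e_\varepsilon\le2q_0\varepsilon/h$. On $[t_0+\delta,t_1]$, $e_\varepsilon\to0$ uniformly. We divide the latter interval into pieces of length at most $\delta$. On each piece we compare $Z_i$ with the autonomous solutions for $g=\min g_i$ and $g=\max g_i+\delta$. The function $\mathcal M_\gamma(g)$ is continuous in $(\gamma,g)$. Letting $\varepsilon\to0$ and then $\delta\to0$, we obtain

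$$Z_i(t)-Z_i(t_0)\to\int_{t_0}^t\mathcal M_\gamma(g_i)\qquad\text{uniformly on }[t_0,t_1].$$

This says that $\varepsilon\xi_i\to\overline x_i-b_i\theta/2$ uniformly. Hence (3.20) holds for small $\varepsilon$, and $u\le\overline u$ by Lemma 3.6. Finally, (3.4) gives $\overline u/2\pi\le V^\theta[\overline{\mathbf x}(t)]+o(1)$ in the rescaled variables. ∎

### 4.3 Resolving collisions

The next lemma treats all clusters at once.

**Lemma 4.2.** *Let $\mathbf x$ solve (P) for some applied stress, let $v$ be its step function, and let $T$ be a collision time. Suppose that $v_\varepsilon(t,\cdot)\preceq V^\theta[\mathbf x(t)]$ for all $\theta>0$ and all $t<T$ close to $T$. Then $\limsup^*v_\varepsilon\le v^*$ on $\{T\}\times\mathbb R$. Moreover, for every small $\rho>0$ there is a time $t_\rho$ with*

$$T\le t_\rho\le T+2\rho^2,\qquad v_\varepsilon(t_\rho,\cdot)\preceq V^{2\rho}[\mathbf x(T)],\tag{4.1}$$

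*where $\mathbf x(T)$ is the configuration after annihilation.*

*Proof.* We define two configurations $\hat{\mathbf x}^\pm$ by replacing each cluster, with limit point $p$, as follows.

- An odd cluster of total orientation $b$ becomes one particle of orientation $b$ at $p-b\rho$.
- An even cluster whose leftmost particle is negative is removed.
- An even cluster whose leftmost particle is positive becomes a positive particle at $p\pm\rho-2\rho$ and a negative particle at $p\pm\rho+2\rho$.

Choose $t_0\in(T-\rho^2,T)$ so close to $T$ that each $x_i(t_0)$ is within $\rho/2$ of its limit. Choose $\theta<\rho/2$ such that $\mathbf x(t_0)-\theta\mathbf b$ is still ordered. By Lemma 2.3, the contribution of a cluster to $V^\theta[\mathbf x(t_0)]$ takes only two values: zero and the orientation of its leftmost particle. Its jumps lie in $(p-\rho,p+\rho)$. Therefore

$$v_\varepsilon(t_0,\cdot)\preceq V^\theta[\mathbf x(t_0)]\le V[\hat{\mathbf x}^\pm].$$

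Let $\hat{\mathbf x}^\pm(t)$ evolve from these data by the differential equation in (P) with stress $\sigma+1$, and put $t_\rho:=t_0+\frac{15}8\rho^2$. As long as each particle is within $4\rho$ of its point $p$ and no collision occurs, single particles and midpoints of pairs have speed $O(1)$. The width $d$ of a pair satisfies $\dot d=-4/d+O(1)$, so that

$$d(t)^2=16\rho^2-8(t-t_0)+O(\rho^3).$$

For small $\rho$, both paths therefore exist on $[t_0,t_\rho]$ and are barrier paths, and $d(t_\rho)=\rho+O(\rho^2)$. By Lemma 4.1,

$$v_\varepsilon\preceq V^{\rho/4}[\hat{\mathbf x}^\pm(t)]\qquad\text{on }[t_0,t_\rho]\times\mathbb R.$$

At a point $x$, the right-hand side is at most $\max\{v^*(T,x'):|x'-x|\le4\rho\}$. Since $t_0<T<t_\rho$ and $\rho$ is arbitrary, the first assertion follows.

At time $t_\rho$ the right-hand side is at most $V^{2\rho}[\mathbf x(T)]+1_{B^\pm}$. Here $B^\pm$ is the union of the intervals of radius $\frac45\rho$ around the points $p\pm\rho$ which belong to pairs. The sets $B^+$ and $B^-$ are disjoint, so the minimum of the two bounds gives (4.1). ∎

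### 4.4 Induction step

Let $\mathbf x$ solve (P) with a stress $\sigma'\ge\sigma$. We call $\mathbf x$ *dominant* if, on each compact interval $[T_k,t_1]\subset[T_k,T_{k+1})$, it is a uniform limit of barrier paths starting at $\mathbf x(T_k)$.

Every solution with $\sigma'>\sigma$ is dominant. There is also a dominant solution with $\sigma'=\sigma$. To see this we use Kamke's convergence theorem [Ha, Chapter II, Theorem 3.2]. It states that if continuous vector fields converge locally uniformly, then non-extendable solutions with a common initial value have a subsequence which converges to a non-extendable solution of the limit equation, uniformly on compact subintervals of its interval of existence. We apply it to the stresses $\sigma+1/n$. If the limit solution ends in finite time, we annihilate as Lemma 2.3 allows and repeat. This happens at most $N/2$ times.

**Lemma 4.3.** *The step function $v$ of a dominant solution satisfies $\limsup^*v_\varepsilon\le v^*$ on $[0,\infty)\times\mathbb R$.*

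*Proof.* The induction hypothesis is that (4.1) holds with $T=T_k$ for all small $\rho$. For $k=0$ it holds with $t_\rho=0$, by Assumption 1.2.

Assume it for $k$, and fix $t_1\in(T_k,T_{k+1})$ and $\theta>0$. Let $\overline{\mathbf x}$ be a barrier path on $[T_k,t_1]$ which starts at $\mathbf x(T_k)$ and stays within $\theta/2$ of $\mathbf x$. For small $\rho$, the shifted path $\overline{\mathbf x}-3\rho\mathbf b$ is a barrier path. Since $\overline{\mathbf x}(t_\rho)=\mathbf x(T_k)+O(\rho^2)$, we have $V^{2\rho}[\mathbf x(T_k)]\le V^{3\rho}[\overline{\mathbf x}(t_\rho)]$. Lemma 4.1 gives

$$v_\varepsilon\preceq V^{4\rho}[\overline{\mathbf x}(t)]\le V^\theta[\mathbf x(t)]\qquad\text{on }[t_\rho,t_1]\times\mathbb R.$$

As $\rho$, $\theta$ and $t_1$ are arbitrary, the lemma holds for $t\in(T_k,T_{k+1})$, and also at $t=0$ if $k=0$. If $T_{k+1}<\infty$, then Lemma 4.2 gives the assertion at $T_{k+1}$ and the induction hypothesis for $k+1$. ∎

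*Proof of Theorem 1.3(1) and (2).* Part (1) follows from Lemma 4.3 with $\sigma'=\sigma$, and symmetry. For $\gamma=0$ the vector field in (P) is locally Lipschitz on $\Omega^n$, so the solution is unique.

Let $\gamma>0$, and let $v_1,v_2$ be the step functions of any solutions with stresses $\sigma_1<\sigma_2$. We apply Lemma 4.3 and its symmetric version to (FK) with a stress $\sigma\in(\sigma_1,\sigma_2)$. This gives $v_1\le v_2$ almost everywhere.

Suppose that a stress admits two different solutions, with step functions $v$ and $v'$. These differ on a set of positive measure. We assign to this stress the nonempty open interval with endpoints

$$\iint\min\{v,v'\}\,e^{-t-|x|}\,dx\,dt\qquad\text{and}\qquad\iint\max\{v,v'\}\,e^{-t-|x|}\,dx\,dt .$$

By the ordering just proved, the intervals of different stresses are disjoint. So there are at most countably many such stresses. ∎

### 4.5 The pinned regime

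*Proof of Theorem 1.3(3).* Let $\tau/\varepsilon\to\infty$ and fix a small $\theta>0$. In Lemma 3.6 we take $\kappa=F_i=\tau/4$ and $\varepsilon\xi_i(0)=x_i^0-b_i\theta/2$. By Assumption 1.2 and (3.4), we can choose $q_0\to0$ such that $u(0)\le\overline u(0)$. Equation (3.19) becomes

$$h\dot X_i=\tau\Big(\sin2\pi X_i+\frac12\Big)+hq_0e^{-ht/2}.$$

Up to the time $t_*:=2h^{-1}\log(4/\tau)$, each $X_i$ moves by at most $(2q_0+2\tau t_*)/h=o(1/h)$. After $t_*$ the last term is at most $\tau/4$. Then $X_i$ can neither cross $\frac34+\mathbb Z$ upwards nor cross $\frac14+\mathbb Z$ downwards.

Hence $\varepsilon\xi_i(t)=\varepsilon\xi_i(0)+o(1)$, uniformly in $t\ge0$. The gaps are then of order $1/\varepsilon$ and the stresses in (3.20) are $O(\varepsilon)=o(\tau)$, so (3.20) holds for all times. Lemma 3.6 and (3.4) give $v_\varepsilon\preceq V^\theta[\mathbf x^0]$ on $[0,\infty)\times\mathbb R$. The symmetric lower bound completes the proof. ∎
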